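\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\numberwithin{prop}{section}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{ex}[prop]{Example}

\newcommand{\dt}{\frac{\partial}{\partial t}}
\newcommand{\brs}[1]{\left| #1 \right|}
\newcommand{\IP}[1]{\left< #1 \right>}
\renewcommand{\bar}[1]{\overline{#1}}
\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\N}{\nabla}
\newcommand{\DD}{\mathbb D}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathcal F}
\newcommand{\bj}{\bar{j}}
\newcommand{\bk}{\bar{k}}
\newcommand{\bl}{\bar{l}}
\newcommand{\bp}{\bar{p}}
\newcommand{\bq}{\bar{q}}
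\newcommand{\bs}{\bar{s}}
\newcommand{\bz}{\bar{z}}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Existence time of pluriclosed and plurinegative flow]{The maximal existence time of pluriclosed and plurinegative flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Streets and Tian conjectured that pluriclosed flow on a compact complex manifold is smooth for as long as its Aeppli class contains a metric. We prove this in every dimension, as a case of a theorem on a larger class of metrics. When written with Hodge operators the flow is well posed for every Hermitian metric, and we determine its existence time whenever $\ii \del \delb \omega \leq 0$. This includes Hopf and Calabi-Eckmann manifolds, which in general carry no pluriclosed metric. The main estimate comes from a maximum principle on the space of holomorphic discs.
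\end{abstract}


\maketitle

\section{Introduction}

In \cite{ST1} Streets and Tian extended K\"ahler-Ricci flow to non-K\"ahler manifolds. Their idea was to add to the Chern-Ricci form torsion terms which are annihilated by $\del \delb$, and which make the resulting operator elliptic once $\del \delb \omega$ is prescribed. In this article we show that the same operator is a trace of the second variation of the area of holomorphic discs, and we use this to find the exact time at which the flow becomes singular. We will work with the following class of metrics, considered by Ivashkovich \cite{Iv}.

\begin{defn} Let $(M^{2n}, g, J)$ be a Hermitian manifold, with $\omega = \ii g_{i \bj} dz^i \wedge d\bz^j$. The metric is \emph{plurinegative} if $\ii \del \delb \omega$ is nonpositive on every complex two-plane in $TM$. This includes \emph{pluriclosed} metrics, for which $\del \delb \omega = 0$.
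\end{defn}

Denote the torsion of the Chern connection, its trace, and the Chern-Ricci form by
\begin{gather*}
T_{i j \bk} = \del_i g_{j \bk} - \del_j g_{i \bk}, \qquad w_i = g^{j \bk} T_{i j \bk}, \qquad \rho = - \ii \del \delb \log \det g.
\end{gather*}
The equation we consider is
\begin{gather} \label{flow}
\dt \omega = - \Phi(\omega), \qquad \Phi(\omega) = \rho + \ii \left( \del \bar{w} - \delb w \right), \qquad \omega(0) = \omega_0.
\end{gather}
The terms involving $w$ are the Hodge terms $- \del \del^* \omega - \delb \delb^* \omega$ of \cite{ST1}, so for pluriclosed $\omega_0$ this is \emph{pluriclosed flow}. We will see that on a compact manifold (\ref{flow}) has a unique maximal solution for any Hermitian $\omega_0$. Its existence time $\tau$ is at most
\begin{gather*}
\tau^* = \sup \left\{ t \geq 0 \ \middle| \ \omega_0 - t \rho(\omega_0) + \delb \alpha + \del \bar{\alpha} > 0 \mbox{ for some } \alpha \in \Lambda^{1,0} \right\}.
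\end{gather*}
In the pluriclosed case $\tau^*$ is the time at which the Aeppli class leaves the positive cone. For K\"ahler-Ricci flow the corresponding bound is attained, by a theorem of Tian-Zhang \cite{TZ}. This led to the following conjecture in a later paper of Streets and Tian.

\begin{conj} \label{conj} (\cite{ST2} Conjecture 5.2) If $(M^{2n}, g_0, J)$ is compact and $g_0$ is pluriclosed, then $\tau = \tau^*$.
\end{conj}

This is the Main Existence Conjecture of the survey \cite{S2}. Among the known cases are manifolds with a Hermitian metric of nonpositive bisectional curvature \cite{S1}, the torsion classes of Bismut-flat metrics and minimal non-K\"ahler surfaces of nonnegative Kodaira dimension \cite{GJS}, and nilmanifolds together with certain solvmanifolds and torus bundles \cite{FSV}. Recently Streets \cite{S3} proved the conjecture on all manifolds which admit a K\"ahler metric. Each of these arguments compares the flow with a special background metric. Our main theorem needs no such background.

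By a \emph{rational curve} we mean a nonconstant holomorphic map $f : \mathbb P^1 \to M$. Its area and degree are
\begin{gather*}
A_g(f) = \frac{1}{2 \pi} \int f^* \omega, \qquad \deg f = \frac{1}{2 \pi} \int f^* \rho = \int f^* c_1(M).
\end{gather*}

\begin{thm} \label{main} Let $(M^{2n}, g_0, J)$ be a compact complex manifold with plurinegative metric. Then the maximal existence time of (\ref{flow}) is
\begin{gather} \label{formula}
\tau = \tau^* = \inf \left\{ \frac{A_{g_0}(f)}{\deg f} \ \middle| \ f \mbox{ a rational curve}, \ 1 \leq \deg f \leq n + 1 \right\},
\end{gather}
where $\inf \emptyset = \infty$. In particular Conjecture \ref{conj} holds in every dimension.
\end{thm}

\noindent Thus the solution is global whenever $c_1(M) = 0$ in $H^2(M, \mathbb R)$. In section 6 we apply this to manifolds with no pluriclosed metric, and show that (\ref{formula}) fails for general Hermitian metrics. Theorem \ref{main} follows quickly from the next estimate, which is an equality for the Fubini-Study metric. Let $\mu(g) \in (0, \infty]$ be the infimum of the areas of rational curves.

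\begin{thm} \label{lifespan} Let $(M^{2n}, g_0, J)$ be a compact complex manifold with plurinegative metric. Then $\tau \geq \mu(g_0) / (n+1)$.
\end{thm}

Let us describe the proof. The point is to bound $g(t)$ from below. The usual Schwarz lemma does this by studying the shortest tangent vector, and it has an error term coming from the curvature of $g_0$. We replace tangent vectors by holomorphic discs $\phi$, and compare the area of $\phi$ at time $t$ with a function of $\brs{\phi'(0)}^2_{g_0}$. The time derivative of the area dominates a sum of $n$ second variations. At an extremal disc each of these is bounded below, and a sufficiently convex comparison function makes one of them large enough to absorb the curvature errors in all of the others.

Several of the tools come from earlier work. The technique of extremal discs of finite area, including their boundary regularity and their variation along a holomorphic frame, is taken from OpenAI's proof of Kobayashi's ampleness conjecture for K\"ahler manifolds \cite{OAI}. It was developed by Li-Sun-Wang-Zhou \cite{LSWZ} and by Qin-Tian \cite{QT1}, \cite{QT2}, who noticed that plurinegativity gives the second variation of area a favorable sign. Du-Guo-Xie \cite{DGX} gave an analytic construction of rational curves on Fano manifolds, and the bound $n+1$ is that of Mori \cite{Mori}. Comparing a profile function with a barrier along a flow is in the spirit of Andrews-Bryan \cite{AB}. Our higher regularity argument adapts the generalized metric of \cite{S1}, \cite{JS}, \cite{GJS}. The steps specific to the present problem are the identity for $\Phi$ in Proposition \ref{trace}, the convexity estimate of Proposition \ref{extremal}, and the maximum principles built on them.

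The remaining sections are arranged as follows. Section 2 contains pointwise identities. In section 3 we prove, for arbitrary Hermitian metrics, that (\ref{flow}) is well posed and that a lower bound for the metric prevents singularities. Section 4 treats holomorphic discs, and in section 5 we prove Theorems \ref{lifespan} and \ref{main}. We close in section 6 with consequences and examples.

\section{Background Calculations}

Here we collect the local formulas needed later. Let $\N$ and $\Omega$ be the Chern connection of $g$ and its curvature. We write $\Phi = \ii \Phi_{i \bj} dz^i \wedge d\bz^j$, so that
\begin{gather*}
\Phi_{i \bj} = P_{i \bj} + \del_{\bj} w_i + \del_i \bar{w_j}, \qquad P_{i \bj} = - \del_i \del_{\bj} \log \det g.
\end{gather*}
As in \cite{ST1}, let $S_{i \bj} = g^{p \bq} \Omega_{p \bq i \bj}$ and $Q^1_{i \bj} = g^{k \bl} g^{p \bq} T_{i k \bq} \bar{T_{j l \bp}}$. The components of $\ii \del \delb \omega$ are
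\begin{gather*}
\Theta_{i \bj k \bl} = g_{i \bj, k \bl} + g_{k \bl, i \bj} - g_{i \bl, k \bj} - g_{k \bj, i \bl},
\end{gather*}
and $g$ is plurinegative exactly when $\Theta(X, \bar{X}, Y, \bar{Y}) \leq 0$ for all $X, Y \in T^{1,0} M$. Set $(\Lambda_g \Theta)_{i \bj} = g^{k \bl} \Theta_{i \bj k \bl}$. When $\Theta = 0$ the first identity below is contained in \cite{ST1}.

\begin{lemma} \label{identities} Every Hermitian metric satisfies
\begin{gather*}
\Phi = S - Q^1 + \Lambda_g \Theta, \qquad \del_j w_i - \del_i w_j = g^{p \bq} \N_p T_{i j \bq}.
\end{gather*}
\begin{proof} Work at a point where $g_{i \bj} = \delta_{ij}$, put $a_{ijk} = \del_i g_{j \bk}$, and sum over repeated indices. Then
\begin{align*}
P_{i \bj} =&\ - g_{p \bp, i \bj} + a_{ipq} \bar{a_{jpq}},\\
\del_{\bj} w_i =&\ g_{p \bp, i \bj} - g_{i \bp, p \bj} - T_{i p \bq} \bar{a_{jpq}},\\
S_{i \bj} =&\ - g_{i \bj, p \bp} + a_{piq} \bar{a_{pjq}}.
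\end{align*}
Since $a_{ipq} - T_{i p \bq} = a_{piq}$, completing the square gives
\begin{gather*}
\Phi_{i \bj} = \Theta_{i \bj p \bp} - g_{i \bj, p \bp} + a_{piq} \bar{a_{pjq}} - T_{i p \bq} \bar{T_{j p \bq}},
\end{gather*}
which is the first identity. Both sides of the second are equal to
\begin{gather*}
g_{j \bp, i p} - g_{i \bp, j p} + a_{jqp} a_{piq} - a_{iqp} a_{pjq}. \qedhere
\end{gather*}
\end{proof}
\end{lemma}

\begin{lemma} \label{pointwise} Let $\phi(z, s)$ be a holomorphic map from an open set of $\CC^2$ to a Hermitian manifold, and put $\phi' = \del_z \phi$, $\zeta = \del_s \phi$. Then
\begin{gather*}
\del_s \del_{\bs} \brs{\phi'}^2 = \re \del_{\bz} \left( \del_z \brs{\zeta}^2 + 2 T(\zeta, \phi', \bar{\zeta}) \right) + \Theta(\phi', \bar{\phi'}, \zeta, \bar{\zeta}).
\end{gather*}
\begin{proof} Let $\sigma = \phi^* g$. Pullback commutes with $\del$ and $\delb$, hence
\begin{align*}
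\Theta(\phi', \bar{\phi'}, \zeta, \bar{\zeta}) =&\ \sigma_{z \bz, s \bs} + \sigma_{s \bs, z \bz} - 2 \re \sigma_{z \bs, s \bz},\\
T(\zeta, \phi', \bar{\zeta}) =&\ \sigma_{z \bs, s} - \sigma_{s \bs, z}.
\end{align*}
Now use the second equation to eliminate $\sigma_{z \bs, s}$ from the first.
\end{proof}
\end{lemma}

\section{Short Time Existence and Regularity}

From now on $M$ is compact. No sign condition on $\Theta$ is used in this section.

\begin{prop} \label{short} Let $(M^{2n}, g_0, J)$ be a compact Hermitian manifold. Then (\ref{flow}) has a unique smooth solution on a maximal interval $[0, \tau)$, and $\Theta$ is constant in time. Moreover $\tau \leq \tau^*$, and every rational curve $f$ satisfies
\begin{gather} \label{curvearea}
A_{g(t)}(f) = A_{g_0}(f) - t \deg f.
\end{gather}
\begin{proof} Since $\del \delb \Phi = 0$, any solution has $\Theta = \Theta_0$, and so by Lemma \ref{identities} solves
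\begin{gather} \label{gflow}
\dt g = - S + Q^1 - \Lambda_g \Theta_0.
\end{gather}
This is a quasilinear system with principal part $g^{p \bq} \del_p \del_{\bq}$, and therefore has a unique maximal solution. Conversely, along that solution $\dt g = - \Phi + \Lambda_g \Xi$, where $\Xi = \Theta - \Theta_0$. Hence, up to terms linear in $\Xi$ and its first derivatives,
\begin{gather*}
\dt \Xi_{i \bj k \bl} = g^{p \bq} \left( \Xi_{i \bj p \bq, k \bl} + \Xi_{k \bl p \bq, i \bj} - \Xi_{i \bl p \bq, k \bj} - \Xi_{k \bj p \bq, i \bl} \right) = g^{p \bq} \Xi_{i \bj k \bl, p \bq}.
\end{gather*}
The last equality holds because $\Xi$ represents a closed $(2,2)$-form. By uniqueness for linear parabolic systems $\Xi \equiv 0$, so $g(t)$ solves (\ref{flow}).

The form $\Phi(\omega) - \rho(\omega_0)$ is of the type $\delb \alpha + \del \bar{\alpha}$, and therefore so is $\omega(t) - \omega_0 + t \rho(\omega_0)$. This gives $\tau \leq \tau^*$, and (\ref{curvearea}) follows from Stokes' theorem.
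\end{proof}
\end{prop}

For pluriclosed metrics the next result is due to Streets \cite{S1}; see also \cite{JS}, \cite{GJS}. In general the $\delb$-operator used in those papers is no longer integrable, and we check that this does no harm.

\begin{thm} \label{extension} Let $(M^{2n}, g(t), J)$ be a solution to (\ref{flow}) on $[0, \tau)$, with $\tau < \infty$. If $g(t) \geq m g_0$ for a constant $m > 0$, then the solution extends smoothly past $\tau$.
\begin{proof} Define a $(2,0)$-form $\beta$ by $\dot{\beta}_{ij} = \del_j w_i - \del_i w_j$ and $\beta(0) = 0$. If $T^0$ is the torsion of $g_0$, then (\ref{flow}) gives $T_{i j \bk} = T^0_{i j \bk} + \del_{\bk} \beta_{ij}$. On the bundle $T^{1,0} \oplus \Lambda^{1,0}$, with sections $V = (X, \xi)$, consider the fixed operator and the moving metric
\begin{gather*}
D_{\bq} V = \left( \del_{\bq} X, \ \del_{\bq} \xi_j + T^0_{i j \bq} X^i \right),\\
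G(V, V) = \brs{X}_g^2 + \brs{\eta}_g^2, \qquad \eta_j = \xi_j - \beta_{ij} X^i.
\end{gather*}
Let $D$ be the $G$-unitary connection with $(0,1)$-part $D_{\bq}$, and let $K = g^{p \bq} [D_p, D_{\bq}]$. In the variables $(X, \eta)$ we have $D_{\bq} = \N_{\bq} + B_{\bq}$ and $D_p = \N_p - B_{\bp}^*$, where $B_{\bq}(X, \eta) = (0, T_{i j \bq} X^i)$. Thus
\begin{gather*}
K = g^{p \bq} \left( [\N_p, \N_{\bq}] + \N_p B_{\bq} + \N_{\bq} B_{\bp}^* - B_{\bp}^* B_{\bq} + B_{\bq} B_{\bp}^* \right).
\end{gather*}
Set $Y^j = g^{j \bl} \bar{\eta_l}$. Using the second identity of Lemma \ref{identities} we find
\begin{align*}
G(K V, V) =&\ (S - Q^1)(X, \bar{X}) - (S - Q^1)(Y, \bar{Y}) + 2 \re \dot{\beta}(X, Y),\\
\dot{G}(V, V) =&\ \dot{g}(X, \bar{X}) - \dot{g}(Y, \bar{Y}) - 2 \re \dot{\beta}(X, Y).
\end{align*}
By (\ref{gflow}) the sum of these is $\Lambda_g \Theta_0 (Y, \bar{Y}) - \Lambda_g \Theta_0 (X, \bar{X})$, which we write as $G_0(\mathcal E V, V)$. Write also $G = G_0(H \cdot, \cdot)$, and note that $\det H = 1$. Let $D^0$ be the connection at time zero and $K^0 = g^{p \bq} [D^0_p, D_{\bq}]$. Since $D_p = D^0_p + H^{-1} (D^0_p H)$, we obtain
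\begin{gather} \label{Heqn}
\dt H - g^{p \bq} D_{\bq} D^0_p H = - g^{p \bq} (D^0_q H)^* H^{-1} (D^0_p H) - H K^0 + \mathcal E.
\end{gather}
The hypothesis $g \geq m g_0$ implies that $K^0$ is bounded and $- C H \leq \mathcal E \leq C H$. Taking the trace of (\ref{Heqn}) yields $(\dt - g^{p \bq} \del_p \del_{\bq}) \tr H \leq C \tr H$. By the maximum principle $H$ is bounded on $[0, \tau)$, and since $\det H = 1$ so is $H^{-1}$. The tensors $g$ and $\beta$ are smooth pointwise functions of $H$, so (\ref{Heqn}) is a uniformly parabolic system for $H$ with scalar principal part.

Suppose first that $\brs{D^0 H}$ is bounded. Then the right side of (\ref{Heqn}) is bounded, and the Krylov-Safonov, $W^{2,1}_p$ and Schauder estimates \cite{Lie}, applied in turn to the entries of $H$, bound all derivatives. Thus $g(t)$ converges smoothly as $t \to \tau$, and Proposition \ref{short} extends the solution.

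Otherwise choose $(x_k, t_k)$ at which $\lambda_k = \max_{M \times [0, t_k]} \brs{D^0 H} \to \infty$ is attained. Take complex coordinates centered at $x_k$ and a $G_0$-unitary frame, and rescale space by $\lambda_k$ and time by $\lambda_k^2$. The same estimates give a subsequence converging smoothly on compact sets to a nonconstant solution of
\begin{gather*}
\left( \dt - g^{p \bq} \del_p \del_{\bq} \right) H = - g^{p \bq} (\del_q H)^* H^{-1} (\del_p H) \leq 0
\end{gather*}
on $\CC^n \times (- \infty, 0]$. The operator is uniformly parabolic, $H$ is bounded, and $\det H = 1$. For a constant vector $V$, the function $f_V = \sup \IP{H V, V} - \IP{H V, V}$ is a nonnegative supersolution with infimum zero. The weak Harnack inequality (\cite{Lie} Chapter VII) gives $p, C > 0$ such that
\begin{gather*}
\left( R^{-2n-2} \int_{-3R^2}^{-2R^2} \int_{B_R} f_V^p \right)^{1/p} \leq C \inf_{B_R \times [-R^2, 0]} f_V,
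\end{gather*}
and the right side tends to zero as $R \to \infty$. So for any finite set of vectors $V$ there is a sequence of points along which all the $f_V$ tend to zero. If the values on this set determine a Hermitian form, then $H$ converges along the sequence to a matrix $H_{\infty}$, which is unchanged when the set is enlarged. It follows that $\sup \IP{H V, V} = \IP{H_{\infty} V, V}$ for every $V$. Hence $0 < H \leq H_{\infty}$ everywhere. Both determinants equal $1$, so $H \equiv H_{\infty}$, a contradiction.
\end{proof}
\end{thm}

\section{Holomorphic Discs}

In this section $g$ is a fixed Hermitian metric. A \emph{disc} is a holomorphic map $\phi$ from the open unit disc $\DD$ to $M$. We write $\phi^r(z) = \phi(rz)$ and
\begin{gather*}
A(\phi) = A_g(\phi) = \frac{1}{2 \pi} \int_{\DD} \phi^* \omega = \frac{1}{\pi} \int_{\DD} \brs{\phi'}^2 dx \, dy.
\end{gather*}
The first lemma is standard.

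\begin{lemma} \label{compact} Let $(M^{2n}, g, J)$ be a compact Hermitian manifold.
\begin{enumerate}
\item If $\phi_k$ are discs with $A(\phi_k) \to a < \infty$, then either a subsequence converges locally uniformly to a disc of area at most $a$, or there is a rational curve of area at most $a$.
\item One has $\mu(g) > 0$, and there are $\epsilon_0, C > 0$ such that $\brs{\phi'(0)}^2 \leq C A(\phi)$ whenever $A(\phi) \leq \epsilon_0$.
\end{enumerate}
\begin{proof} If the derivatives are locally bounded, apply the Arzel\`a-Ascoli theorem and Fatou's lemma. If not, Brody's rescaling \cite{Br} produces a nonconstant map $f : \CC \to M$ of area at most $a$. Its graph has finite area in $\mathbb P^1 \times M$, so the closure of the graph is analytic by Bishop's theorem \cite{Bi}, and $f$ extends to $\mathbb P^1$. This proves (1).

A compact curve cannot lie in a coordinate ball, so Lelong's inequality gives $\mu(g) > 0$. If the last claim fails there are discs with $A(\phi_k) \to 0$ and $\brs{\phi_k'(0)}^2 > k A(\phi_k)$. By (1) a subsequence converges to a constant, and so eventually maps $\{ \brs{z} \leq \frac{1}{2} \}$ into a fixed coordinate ball. This contradicts the mean value inequality for $\phi_k'$.
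\end{proof}
\end{lemma}

Call a disc $\phi$, or a holomorphic section of $\phi^* T^{1,0} M$, \emph{regular} if it is of class $W^{1,3}$ on $\DD$. Regular discs and sections are continuous on $\bar{\DD}$. We denote by $\mathcal C : L^3 \to W^{1,3}$ the Cauchy transform on a disc, which is a right inverse of $\del_{\bz}$.

\begin{lemma} \label{frame} Let $\phi$ be a regular disc. There are regular sections $e_1, \dots, e_n$ which form a basis at each point of $\bar{\DD}$ and are orthonormal on $\del \DD$.
\begin{proof} In a $W^{1,3}$ trivialization over $\bar{\DD}$, holomorphic sections are the solutions of $\del_{\bz} v + B v = 0$, where $B \in L^3$. Extend $B$ by zero to $\CC$. On any small disc the equation $v = I - \mathcal C(B v)$ can be solved by iteration, giving an invertible matrix solution of class $W^{1,3}$. Two such solutions differ by a holomorphic matrix, so they define a holomorphic vector bundle on $\CC$. This bundle is trivial, and we obtain a regular frame on $\bar{\DD}$. Let $\Gamma \in W^{1,3}$ be its Gram matrix.

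By the Wiener-Masani theorem \cite{WM}, a continuous positive definite matrix function on the circle equals $W^* W$ almost everywhere, for some holomorphic $W$ on $\DD$ with $W$ and $W^{-1}$ bounded. Apply this to $\Gamma$. Changing our frame by $U = W^{-1}$ proves the lemma, provided $U \in W^{1,3}$. Now $\del_z (\Gamma^{-1} W^*) = (\del_z \Gamma^{-1}) W^* \in L^3$, so that $\Gamma^{-1} W^* = W_1 + W_2$ with $W_1 \in W^{1,3}$ and $W_2$ bounded and antiholomorphic. On the circle $U = \Gamma^{-1} W^*$ almost everywhere. Thus $U - W_2$ is a bounded harmonic function with the boundary values of $W_1$, and it lies in $W^{1,3}$ by the $L^p$ estimate for the Dirichlet problem. Hence $U' = \del_z (U - W_2) \in L^3$.
\end{proof}
\end{lemma}

For a function $Y$ on $\DD$ and $0 < r < 1$, set
\begin{gather*}
[Y]_r = \frac{1}{\pi} \int_{\brs{z} < r} \re \del_{\bz} Y \, dx \, dy = \frac{1}{2 \pi} \int_0^{2 \pi} \re \left( z Y \right) (r e^{\ii \theta}) \, d \theta.
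\end{gather*}

\begin{lemma} \label{variation} Let $\phi$ be a regular disc and $\zeta$ a regular section. The limit
\begin{gather*}
L(\zeta) = \lim_{r \to 1} \left[ \del_z \brs{\zeta}^2 + 2 T(\zeta, \phi', \bar{\zeta}) \right]_r
\end{gather*}
exists, and
\begin{gather} \label{shift}
L(z \zeta) = L(\zeta) + \frac{1}{2 \pi} \int_{\del \DD} \brs{\zeta}^2 d \theta.
\end{gather}
There is a family of discs $\phi_s$, holomorphic in $(z,s)$ for small $s \in \CC$, with $\phi_0 = \phi$ and $\del_s \phi_s|_{s = 0} = \zeta$, such that $A(\phi_s)$ is smooth in $s$. If $g$ is plurinegative, then
\begin{gather} \label{levi}
\del_s \del_{\bs} A(\phi_s) |_{s = 0} \leq L(\zeta).
\end{gather}
\begin{proof} Take charts $\psi_a$ with a subordinate partition of unity $\chi_a$. For $y$ near $x$ the map
\begin{gather*}
y \mapsto \sum_a \chi_a(x) (d \psi_a)_x^{-1} \left( \psi_a(y) - \psi_a(x) \right) \in T^{1,0}_x M
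\end{gather*}
is holomorphic, with differential the identity at $x$. Let $E_x$ be its local inverse, which depends smoothly on $x$. Using the frame of Lemma \ref{frame}, put $\Psi(z, v) = E_{\phi(z)} ( v^j e_j(z) )$ for small $v \in \CC^n$. A map $z \mapsto \Psi(z, v(z))$ is holomorphic exactly when
\begin{gather*}
\del_{\bz} v + b(z, v) = 0, \qquad b = (\del_v \Psi)^{-1} \del_{\bz} \Psi.
\end{gather*}
The function $b$ is holomorphic in $v$ and is dominated by a fixed function in $L^3(\DD)$. It vanishes to second order at $v = 0$, because $\phi$ and the $e_j$ are holomorphic. Therefore $\mathcal N(v) = v + \mathcal C( b(\cdot, v) )$ is a holomorphic map near the origin of $W^{1,3}(\DD, \CC^n)$, whose differential at the origin is the identity. Writing $\zeta = c^j e_j$, we set
\begin{gather*}
\phi_s = \Psi \left( \cdot, \mathcal N^{-1}(s c) \right).
\end{gather*}
This family is holomorphic and has the required derivative. Moreover $s \mapsto \brs{\phi_s'}^2$ is smooth with values in $L^1(\DD)$, so we may differentiate under the integral. Integrate Lemma \ref{pointwise} over $\{\brs{z} < r\}$ and let $r \to 1$. This shows that $L(\zeta)$ exists and that
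\begin{gather*}
\del_s \del_{\bs} A(\phi_s) |_{s = 0} = L(\zeta) + \frac{1}{\pi} \int_{\DD} \Theta(\phi', \bar{\phi'}, \zeta, \bar{\zeta}) \, dx \, dy,
\end{gather*}
which gives (\ref{levi}). Finally, replacing $\zeta$ by $z \zeta$ multiplies the expression in brackets by $\brs{z}^2$ and adds $\bz \brs{\zeta}^2$. This gives (\ref{shift}).
\end{proof}
\end{lemma}

We now reach the identity which links discs to the flow. The torsion terms in the second variation add up to exactly the torsion terms of $\Phi$.

\begin{prop} \label{trace} Let $\phi$ be a regular disc and $\{e_j\}$ any frame as in Lemma \ref{frame}. Then
\begin{gather*}
\sum_{j = 1}^n L(e_j) = - \frac{1}{2 \pi} \int_{\DD} \phi^* \Phi(\omega).
\end{gather*}
\begin{proof} Let $N$ be the Gram matrix of the frame. As the frame is holomorphic, $\del_z \del_{\bz} \log \det N = - P(\phi', \bar{\phi'})$. Hence the right side equals
\begin{gather*}
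\lim_{r \to 1} \left[ \tr \left( N^{-1} \del_z N \right) - 2 w(\phi') \right]_r,
\end{gather*}
while the left side equals
\begin{gather*}
\lim_{r \to 1} \Big[ \tr \left( \del_z N \right) - 2 \sum_j T(\phi', e_j, \bar{e_j}) \Big]_r.
\end{gather*}
Since $w(\phi')$ is the contraction of $T(\phi', e_j, \bar{e_k})$ with $N^{-1}$, the two expressions in brackets differ by at most $C \brs{N - I} ( \brs{d N} + \brs{\phi'} )$. Let $\DD_{\epsilon} = \{1 - \epsilon < \brs{z} < 1\}$. Because $N = I$ on $\del \DD$, the Poincar\'e inequality gives $\| N - I \|_{L^2(\DD_{\epsilon})} \leq C \epsilon \| d N \|_{L^2(\DD_{\epsilon})}$, and so
\begin{gather*}
\frac{1}{\epsilon} \int_{\DD_{\epsilon}} \brs{N - I} \left( \brs{d N} + \brs{\phi'} \right) \leq C \int_{\DD_{\epsilon}} \left( \brs{d N}^2 + \brs{\phi'}^2 \right) \to 0.
\end{gather*}
Thus the difference tends to zero along some sequence of radii. Both limits exist, so they agree.
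\end{proof}
\end{prop}

Next fix a second Hermitian metric $h$, and choose $\kappa \geq 0$ so that its Chern curvature satisfies $\Omega^h(X, \bar{X}, Y, \bar{Y}) \leq \kappa \brs{X}_h^2 \brs{Y}_h^2$. For a disc $\phi$ put
\begin{gather*}
u(\phi) = \brs{\phi'(0)}_h^2.
\end{gather*}

\begin{prop} \label{extremal} Let $g$ be plurinegative, let $F$ be a smooth nondecreasing function on $[0, \infty)$, and let $0 < R \leq \infty$. Suppose that $\phi$ minimizes $A - F(u)$ among discs with $u < R$, and that $u(\phi) > 0$. Then
\begin{gather} \label{rough}
- \frac{1}{2 \pi} \int_{\DD} \phi^* \Phi(\omega) \geq - (n+1).
\end{gather}
If in addition $F' > 0$ and $F'' \geq (n-1) \kappa F'$, then
\begin{gather} \label{fine}
- \frac{1}{2 \pi} \int_{\DD} \phi^* \Phi(\omega) \geq 0.
\end{gather}
\begin{proof} Write $\xi = \phi'(0)$ and $u = u(\phi)$. The area of $\phi$ is finite, and comparison with $\phi^r$ gives, as $r \to 1$,
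\begin{gather} \label{radial}
\frac{1}{\pi} \int_{r < \brs{z} < 1} \brs{\phi'}_g^2 \leq F(u) - F(r^2 u) = (1 - r^2) \left( u F'(u) + o(1) \right).
\end{gather}
If $d = 1 - \brs{z}$ is small, the disc $y \mapsto \phi(z + d y)$ therefore has area $O(d)$, and Lemma \ref{compact} gives $\brs{\phi'(z)}^2 \leq C / d$. Combined with (\ref{radial}), this bounds the integral of $\brs{\phi'}^3$ over $\{2^{-k-1} \leq d \leq 2^{-k}\}$ by $C 2^{-k/2}$. Hence $\phi$ is regular. Take a frame as in Lemma \ref{frame}, which we are free to rotate by a constant unitary matrix. By Proposition \ref{trace} we must estimate $\sum L(e_j)$.

Given a regular section $\zeta$, let $\phi_s$ be the family of Lemma \ref{variation}. Then $\phi_s'(0)$ is a holomorphic vector field along the curve $s \mapsto \phi_s(0)$. Let $\eta$ be its covariant derivative at $s = 0$ for the Chern connection of $h$. Minimality and (\ref{levi}) yield
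\begin{gather} \label{stability}
L(\zeta) \geq F'(u) \left( \brs{\eta}_h^2 - \Omega^h \big( \zeta(0), \bar{\zeta(0)}, \xi, \bar{\xi} \big) \right) + F''(u) \brs{ \IP{\eta, \xi}_h }^2.
\end{gather}
If $\zeta(0) = 0$ then $\eta = \zeta'(0)$. Taking $\zeta = z^2 e_j$ and $\zeta = z e_j$ and using (\ref{shift}), we obtain $L(e_j) + 2 \geq 0$ and
\begin{gather} \label{qj}
L(e_j) + 1 \geq q_j := F'(u) \brs{e_j(0)}_h^2 + F''(u) \brs{ \IP{e_j(0), \xi}_h }^2.
\end{gather}
Rotate the frame so that $\IP{e_j(0), \xi}_h = 0$ for $j \geq 2$. Then $L(e_j) \geq -1$ for $j \geq 2$, while $L(e_1) \geq -2$. This proves (\ref{rough}).

Now assume the further conditions on $F$, and rotate the frame instead so that $\xi = c \, e_1(0)$ for some $c \in \CC$. Since $F'' \geq 0$, taking $\zeta = e_j$ in (\ref{stability}) gives $L(e_j) \geq - \kappa u q_j$. We use this if $q_j \leq 1$, and (\ref{qj}) if $q_j > 1$. In either case
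\begin{gather} \label{loss}
L(e_j) \geq - \kappa u.
\end{gather}
For $j = 1$ more is true. Write $\phi' = c^j(z) e_j$, where the $c^j$ are holomorphic. The function $\sum \brs{c^j}^2$ is subharmonic and equals $\brs{c}^2$ at the origin. Moreover $\brs{\phi'}_g^2 = (1 + o(1)) \sum \brs{c^j}^2$ uniformly as $\brs{z} \to 1$. So (\ref{radial}) implies $\brs{c}^2 \leq u F'(u)$, and by (\ref{qj})
\begin{gather*}
L(e_1) \geq \frac{u F'(u) + u^2 F''(u)}{\brs{c}^2} - 1 \geq \frac{u F''(u)}{F'(u)} \geq (n-1) \kappa u.
\end{gather*}
Adding (\ref{loss}) for $j = 2, \dots, n$ proves (\ref{fine}).
\end{proof}
\end{prop}

\section{The Maximal Existence Time}

In this section $g(t)$ is the maximal solution to (\ref{flow}) with plurinegative initial metric. It remains plurinegative by Proposition \ref{short}. We take $h = g_0$ and write $A_t = A_{g(t)}$. For a disc of finite area,
\begin{gather*}
\dt A_t(\phi) = - \frac{1}{2 \pi} \int_{\DD} \phi^* \Phi(\omega(t)),
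\end{gather*}
and this is the quantity estimated in Proposition \ref{extremal}. We apply the maximum principle twice, first to discs with large derivative and then to the rest.

\begin{prop} \label{large} Let $0 < a < \mu(g_0)$. There is $R < \infty$ such that
\begin{gather*}
A_t(\phi) \geq a - (n+1) t
\end{gather*}
for all $t < \tau$ and all discs with $u(\phi) \geq R$. The same lower bound holds for the area of every rational curve.
\begin{proof} By Lemma \ref{compact} there is $R > 1$ such that $A_0(\phi) \leq a$ implies $u(\phi) \leq R - 1$. Choose a smooth nondecreasing $F$ equal to $0$ on $[0, R-1]$ and to $a$ on $[R, \infty)$. Fix $\epsilon > 0$ and $t_1 < \tau$, and for $t \in [0, t_1]$ let
\begin{gather*}
\FF(\phi, t) = A_t(\phi) - F(u(\phi)) + (n + 1 + \epsilon) t.
\end{gather*}
Then $\FF \geq -a$, and $\FF(\cdot, 0) \geq 0$. Suppose that $\inf \FF < 0$. Take a minimizing sequence $(\phi_k, s_k)$ with $s_k \to t$ and $A_{s_k}(\phi_k) \to a' < \infty$. Then also $A_t(\phi_k) \to a'$.

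We claim there is no rational curve $f$ with $A_t(f) \leq a'$. Given one, parametrize it so that $f'(0) \neq 0$. For large $\lambda$ the disc $\psi(z) = f(\lambda z)$ has $u(\psi) \geq R$ and $A_t(\psi) < a'$. This leads to
\begin{gather*}
\FF(\psi, t) < a' - a + (n + 1 + \epsilon) t \leq \inf \FF,
\end{gather*}
which is impossible. By Lemma \ref{compact} a subsequence of $\phi_k$ therefore converges to a disc $\phi$, and $(\phi, t)$ minimizes $\FF$. Since the minimum is negative, $t > 0$ and $u(\phi) > 0$. Hence $\dt \FF(\phi, t) \leq 0$, whereas (\ref{rough}) gives $\dt \FF(\phi, t) \geq \epsilon$.

We conclude that $\FF \geq 0$. Letting $\epsilon \to 0$ and $t_1 \to \tau$ proves the first assertion. The second follows by applying the first to the discs $f(\lambda z)$.
\end{proof}
\end{prop}

\begin{prop} \label{lower} If $(n+1) \tau < \mu(g_0)$, then there is $m > 0$ such that $g(t) \geq m g_0$ for all $t < \tau$.
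\begin{proof} Choose $a$ with $(n+1) \tau < a < \mu(g_0)$. Let $R$ be given by Proposition \ref{large} and set $\delta = a - (n+1) \tau > 0$. Define
\begin{gather*}
F(u) = m \int_0^u e^{(n-1) \kappa v} dv.
\end{gather*}
By Lemma \ref{compact} every disc satisfies $A_0(\phi) \geq \min \{ \epsilon_0, u(\phi) / C \}$. We may therefore fix $m > 0$ so small that $F(R) \leq \delta$, and that $A_0(\phi) \geq F(u(\phi))$ whenever $u(\phi) \leq R$. Given $\epsilon > 0$ and $t_1 < \tau$, consider
\begin{gather*}
\FF(\phi, t) = A_t(\phi) - F(u(\phi)) + \epsilon t, \qquad u(\phi) \leq R, \quad t \in [0, t_1].
\end{gather*}
Suppose that $\inf \FF < 0$, and take a minimizing sequence along which the times and areas converge. The limit of the areas is at most $\delta + \inf \FF < \delta$. By Proposition \ref{large} rational curves have area at least $\delta$ at all times, so Lemma \ref{compact} provides a minimizer $(\phi, t)$. It has $t > 0$ and $u(\phi) > 0$. It also has $A_t(\phi) < \delta$, so that $u(\phi) < R$, again by Proposition \ref{large}. Now $\dt \FF(\phi, t) \leq 0$ by minimality, while (\ref{fine}) gives $\dt \FF(\phi, t) \geq \epsilon$, a contradiction.

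Thus $\FF \geq 0$. As $m$ is independent of $\epsilon$ and $t_1$, we have $A_t(\phi) \geq m u(\phi)$ whenever $t < \tau$ and $u(\phi) \leq R$. Given any disc $\phi$, apply this to $\phi^r$, divide by $r^2$ and let $r \to 0$. The result is $\brs{\phi'(0)}^2_{g(t)} \geq m \brs{\phi'(0)}^2_{g_0}$. Every tangent direction is tangent to a disc, so the proof is complete.
\end{proof}
\end{prop}

\begin{proof}[Proof of Theorem \ref{lifespan}] If $(n+1) \tau < \mu(g_0)$ then $\tau$ is finite. Proposition \ref{lower} and Theorem \ref{extension} extend the solution past $\tau$, contradicting maximality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Denote the infimum in (\ref{formula}) by $\tau'$. Integrating a positive form $\omega_0 - t \rho(\omega_0) + \delb \alpha + \del \bar{\alpha}$ over a rational curve shows that $\tau^* \leq \tau'$, and $\tau \leq \tau^*$ by Proposition \ref{short}. It remains to prove $\tau' \leq \tau$ when $\tau < \infty$.

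Theorem \ref{lifespan}, applied with initial metric $g(t)$, gives $\mu(g(t)) \leq (n+1)(\tau - t)$. So for each $t < \tau$ there is a rational curve $f$ with
\begin{gather*}
A_t(f) < (n+2)(\tau - t).
\end{gather*}
Its area stays positive on $[t, \tau)$, so (\ref{curvearea}) forces the integer $\deg f$ to be at most $n+1$. If $\deg f \leq 0$ then $A_t(f) \geq A_0(f) \geq \mu(g_0)$, which cannot happen for $t$ close to $\tau$. For such $t$ we thus have $1 \leq \deg f \leq n+1$, and
\begin{gather*}
\tau' \leq \frac{A_0(f)}{\deg f} = t + \frac{A_t(f)}{\deg f} \leq t + (n+2)(\tau - t).
\end{gather*}
Letting $t \to \tau$ finishes the proof.
\end{proof}

\section{Global Solutions and Examples}

We first record two consequences of the main theorems.

\begin{cor} \label{global} Let $(M^{2n}, g_0, J)$ be a compact complex manifold with plurinegative metric.
\begin{enumerate}
\item The solution to (\ref{flow}) exists on $[0, \infty)$ if and only if $M$ has no rational curve of positive degree. This is the case if $c_1(M) = 0$ in $H^2(M, \mathbb R)$.
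\item If the Chern curvature of $g_0$ satisfies $\Omega(X, \bar{X}, X, \bar{X}) \leq k \brs{X}^4$ for some $k > 0$, then $\tau \geq \frac{2}{(n+1) k}$.
\end{enumerate}
\begin{proof} Item (1) follows from (\ref{formula}) and (\ref{curvearea}). For (2), let $f$ be a rational curve. Away from the zeros of $f'$ we have $- \del_z \del_{\bz} \log \brs{f'}^2 \leq k \brs{f'}^2$. By the Gauss-Bonnet formula the left side has integral at least $2 \pi$. Thus $\mu(g_0) \geq 2 / k$, and Theorem \ref{lifespan} applies.
\end{proof}
\end{cor}

\noindent Item (1) contains the long time existence part of the conjecture of Fino-Vezzoni \cite{FV} on pluriclosed flow when $c_1 = 0$. It also applies to manifolds on which pluriclosed flow cannot be started.

\begin{ex} Let $M$ be the quotient of $\CC^n \setminus \{0\}$ by $z \mapsto \frac{1}{2} z$, with $n \geq 3$. Put $v = \log \brs{z}^2$ and $\chi = \ii \del \delb v \geq 0$. The standard metric $\omega = \chi + \ii \del v \wedge \delb v$ satisfies
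\begin{gather*}
\ii \del \delb \omega = - \chi \wedge \chi,
\end{gather*}
and so is plurinegative. It follows that the nonzero semipositive form $\chi^{n-1}$ is $\del \delb$-exact, so by Stokes' theorem $M$ has no pluriclosed metric. Since $b_2(M) = 0$, the solution to (\ref{flow}) is global for every plurinegative initial metric. The same conclusion holds on the Calabi-Eckmann manifolds $S^{2p+1} \times S^{2q+1}$, $p, q \geq 1$. There the product metric is plurinegative, as $\ii \del \delb \omega$ is a negative multiple of $\chi_1^2 + \chi_2^2$, where $\chi_1, \chi_2$ are the Fubini-Study forms pulled back from $\mathbb P^p$ and $\mathbb P^q$.
\end{ex}

Finally, a classical construction of Blanchard and Calabi shows that the hypothesis on $\del \delb \omega_0$ cannot be dropped.

\begin{ex} The twistor space of a flat four-torus is the quotient of the total space of $\mathcal O(1) \oplus \mathcal O(1) \to \mathbb P^1$ by a lattice of sections. Let $M$ be its pullback by a double cover $C \to \mathbb P^1$, where $C$ is an elliptic curve. The base and fibers of $M \to C$ are tori, so $M$ contains no rational curve. On the other hand the zero section has normal bundle of degree $4$, so that $\int_C c_1(M) = 4$. Hence $\tau \leq \tau^* < \infty$ for every Hermitian metric on $M$, although the infimum in (\ref{formula}) is infinite.
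\end{ex}

\end{document}
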